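\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\DeclareMathOperator{\betti}{b_1}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\free}{\mathbb{F}}
\newcommand{\zee}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\group}[1]{\langle #1\rangle}
\newcommand{\len}[1]{\Vert #1\Vert}
\newcommand{\term}[1]{\emph{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Explicit bounds on Krull dimension]{Krull dimension for limit
  groups:\\ explicit bounds}
\author{Claude}
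\date{Autonomous unpublished manuscript}
\keywords{limit group, Krull dimension, hierarchy, $L^2$--Betti number}
\subjclass[2020]{Primary: 20F65; Secondary: 20E05, 20E06, 20F70}

\begin{document}

\begin{abstract}
  Louder proved that limit groups have finite Krull dimension. We show
  that the longest chain of proper epimorphisms of $N$--generated limit
  groups has length between $3\cdot2^{N-2}$ and $(4N)^{2N^2}$. The upper
  bound is a case of a theorem on CSA groups with cyclic hierarchies. That
  theorem is sharp, for large heights, up to a constant factor in the
  exponent. It also yields finite Krull dimension over every hyperbolic
  group with a hierarchy over virtually cyclic subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Over a field, the number of unknowns is the dimension of affine space: a
descending sequence of irreducible subvarieties of $\mathbb{C}^N$ has at
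most $N$ steps. Over a nonabelian free group $\free$, the irreducible
solution sets of coefficient free equations in $N$ unknowns are the sets
$\Hom(L,\free)$, where $L$ is a limit group quotient of $\free_N$, and
inclusions among them are dual to epimorphisms~\cite{sela}. This paper is
about how fast the resulting dimension grows with $N$.

\begin{definition}
  A finitely generated group $L$ is a \term{$\Gamma$--limit group} if each
  finite subset of $L$ is embedded by some homomorphism $L\to\Gamma$. A
  \term{limit group} is an $\free$--limit group. A \term{chain} of
  \term{length} $k$ is a sequence
  \[L_0\onto L_1\onto\dotsb\onto L_k\]
  of proper, that is noninjective, epimorphisms. Let $D(N)$ be the
  supremum of the lengths of chains of $N$--generated limit groups.
\end{definition}

Answering a question of Sela, Louder proved that $D(N)$ is
finite~\cite{louderII,louder}. His proof aligns JSJ decompositions by
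applying Ramsey's theorem repeatedly inside an induction, and we know of no
explicit upper bound for $D(N)$ in the literature. For the special chains
in which every map is strict, the length is at most
$3N$~\cite{louderI,houcine}. General chains turn out to be much longer.

\begin{theorem}[Explicit Krull dimension]
  \label{thr:main}
  Let $N\geq2$. Every chain of limit groups with $\betti(L_0)\leq N$ has
  length less than $(4N)^{2N^2}$. Moreover,
  \[3\cdot2^{N-2}\leq D(N)<(4N)^{2N^2}.\]
\end{theorem}

The upper bound needs only two properties of limit groups.

\begin{definition}[CSA; height]
  A group is \term{CSA} if it is torsion free and its maximal abelian
  subgroups are malnormal. Finitely generated free abelian groups have
  \term{height} $0$. A group $G$ has height $\hgt(G)\leq h$ if it is the
  fundamental group of a finite graph of groups whose vertex groups have
  height at most $h-1$, and whose edge groups are cyclic, possibly trivial,
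  and closed under taking roots in $G$.
\end{definition}

\begin{theorem}[Chains of bounded height]
  \label{thr:height}
  Let $D(b,h)$ be the supremum of the lengths of chains of CSA groups of
  height at most $h$ with $\betti(L_0)\leq b$.
  \begin{enumerate}
  \item If $b\geq2$ then $D(b,h)<(4b(h+1)+1)^{b^2}$.
  \item If $b\geq4$ and $h\geq b^2$ then
    $D(b,h)\geq(h/b^2)^{\lfloor(b-2)^2/4\rfloor}$.
  \end{enumerate}
  In particular $\log D(b,h)=\Theta(b^2\log h)$, uniformly for $b\geq4$ and
  $h\geq b^3$.
\end{theorem}

Fujiwara and Sela~\cite{fs} point out that finiteness of Krull dimension
over a nonelementary hyperbolic group $\Gamma$ is open, and show that it
would force the set of exponential growth rates of $\Gamma$ to have order
type $\omega^\omega$. We obtain both statements for the nonelementary groups
in the following class, which contains all hyperbolic graphs of free groups
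with cyclic edge groups.

\begin{theorem}[Hyperbolic targets]
  \label{thr:hyperbolic}
  Let $\Gamma$ be a hyperbolic group which is built from finite groups by
  finitely many amalgamations and HNN extensions over virtually cyclic,
  possibly finite, subgroups. Then chains of $N$--generated
  $\Gamma$--limit groups have length bounded in terms of $\Gamma$ and $N$.
\end{theorem}

Two problems are left open. One is the case of an arbitrary hyperbolic
group. The other is the order of $\log D(N)$, which we only locate between
$N$ and $N^2\log N$.

The proofs do not use Louder's theorem or JSJ theory. Instead we follow a
single cyclic hierarchy down the chain, repairing it when an edge group
dies, and we allow it to describe a group which merely maps onto the
current term. That a dying edge leaves a free product of smaller pieces is
an idea taken from Louder's use of Scott complexity. Between repairs, a
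proper epimorphism lowers the first $L^2$--Betti number, and we induct on
that. The method of proving that a map out of an amalgam is injective by
comparing dimensions over a division ring is due to
Jaikin-Zapirain~\cite{jaikin}, and was extended to HNN extensions by
Jaikin-Zapirain and Morales~\cite{jm}. They work inside free pro-$p$ groups.
Theorem~\ref{thr:rigidity} is a version for arbitrary locally indicable
targets, and it takes the place of Louder's analysis of adjunctions of
roots.

\section{Preliminaries}

In this section we define a dimension for locally indicable groups and
compute it along a hierarchy. We write $[g,h]=ghg^{-1}h^{-1}$, and $Z_G(c)$
is the centralizer of $c$ in $G$. A torsion free group is CSA if and only
if, for each $c\neq1$, the group $Z_G(c)$ is abelian and
\begin{equation}
  \label{eq:csa}
  gcg^{-1}\in Z_G(c)\implies g\in Z_G(c).
\end{equation}
A finitely generated subgroup of a group of height at most $h$ has height at
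most $h$. Indeed, it acts cocompactly on a subtree of the Bass--Serre tree,
with cyclic edge groups and hence finitely generated vertex groups.

For a left ordered group $H$, let $\Q((H))$ be the left $\Q H$--module of
formal sums $\sum_{h\in H} a_hh$ with well ordered support.

\begin{theorem}[Hughes-free division rings (\cite{jl}, {\cite[\S8]{grater}})]
  \label{thr:division}
  For each countable locally indicable group $H$ there is a division ring
  $\D_H$, containing $\Q H$ and generated by it, with these properties.
  \begin{itemize}
  \item If $A<H$, the division subring generated by $\Q A$ is $\D_A$.
  \item $H$ has a Conradian left order, and for each such order the action
    of $\Q H$ on $\Q((H))$ extends to an action of $\D_H$.
  \end{itemize}
\end{theorem}

\begin{lemma}
  \label{lem:series}
  The map $\D_H\to\Q((H))$, $f\mapsto f\cdot1$, is injective and
  $\Q H$--linear. For $A<H$ it carries $\D_A$ into $\Q((A))$.
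\end{lemma}

\begin{proof}
  Nonzero elements of $\D_H$ act invertibly, which gives the first
  statement. The order restricts to a Conradian order on $A$, so $\D_A$ has
  an action of its own on $\Q((A))$. The elements of $\D_A$ for which the
  two actions agree on $\Q((A))$ form a division subring containing $\Q A$,
  and this must be all of $\D_A$.
\end{proof}

Let $H$ be finitely generated and locally indicable, and let $I_H$ be the
augmentation ideal of $\Q H$. Set
\[V(H)=\D_H\otimes_{\Q H}I_H,\qquad\delta(H)=\dim_{\D_H}V(H).\]
For $H\neq1$, $\delta(H)-1$ is the first $L^2$--Betti number of $H$. The
vectors $dh=1\otimes(h-1)$ span $V(H)$ and satisfy $d(gh)=dg+g\,dh$. Thus
$h*v=hv+dh$ is an affine action of $H$ on $V(H)$. Let $U(H)$ be the kernel
of the linear map $\partial\colon V(H)\to\D_H$ given by
$\partial(dh)=h-1$. It has codimension one if $H\neq1$, so only the trivial
group has $\delta=0$. An inclusion $A<H$ induces a $\D_A$--linear map
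$V(A)\to V(H)$ which respects $d$ and $\partial$.

Each $c\neq1$ has a unique fixed point $p(c)=(1-c)^{-1}dc$, and
$\partial p(c)=-1$. Commuting nontrivial elements therefore have the same
fixed point. In particular $\delta(H)=1$ if $H$ is nontrivial and abelian.

\begin{definition}[Separated]
  $H$ is \term{separated} if $p(a)\neq p(b)$ whenever $[a,b]\neq1$.
\end{definition}

\begin{definition}[Hierarchy]
  A \term{hierarchy} for $G$ is a finite rooted tree of subgroups, called
  \term{nodes}, with root $G$. The leaves are finitely generated free
  abelian groups, possibly trivial. Every other node $N$ has children $A$
  and $B$, or a single child $A$, and has one of the forms
  \[
    \text{(a) }A*B,\qquad\text{(b) }A*_{\group{c}}B,\qquad
    \text{(c) }\group{A,t\mid tct^{-1}=c'},
  \]
  where $c$ and $c'$ have infinite order. Nodes of types (b) and (c) are
  \term{$\zee$--nodes}, and $c$ and $c'$ are their \term{edge elements}.
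\end{definition}

A group of finite height has a hierarchy, obtained by removing edges one at
a time. A nonseparating edge with trivial group splits off a free factor
$\zee$.

\begin{lemma}
  \label{lem:delta}
  Suppose that $G$ has a hierarchy.
  \begin{enumerate}
  \item $G$ is locally indicable.
  \item In cases \textup{(a)}, \textup{(b)} and \textup{(c)} respectively,
    $\delta(N)$ equals
    \[\delta(A)+\delta(B),\qquad\delta(A)+\delta(B)-1,\qquad\delta(A).\]
  \item Every node satisfies $\delta(N)\leq\betti(N)\leq\betti(G)$.
  \item Let $H$ be locally indicable, and suppose that
    $\psi\colon G\onto H$ kills no edge element. If $\delta(H)\geq\delta(G)$
    then $\delta(\psi(N))=\delta(N)$ for every node $N$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By~\cite[Theorem~4.2]{howie}, the quotient of a free product of two
  locally indicable groups by one cyclically reduced word is locally
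  indicable, provided the word has length at least two and is not a proper
  power. This proves (1) by induction.

  The augmentation ideal represents derivations. So $V(N)$ is the direct
  sum of the spaces induced from the children, and of $\D_N\,dt$ in case
  (c), modulo the derivative of the defining relation. In case (b) this
  identifies the two nonzero vectors $dc$. In case (c) it reads
  $(1-c')\,dt=dc'-t\,dc$ and eliminates $dt$. This proves (2). The function
  $\betti$ obeys the same three formulas with $\geq$ in place of equality,
  and the children of a $\zee$--node have $\betti\geq1$ by (1). This
  proves (3).

  In (4) the images of the same vectors span $V(\psi(N))$ and satisfy the
  same relation, with $\psi(c)\neq1$. So the images of the nodes obey the
  three formulas with $\leq$. Hence the defect $\delta(N)-\delta(\psi(N))$
  is at least the sum of the defects of the children. It is nonnegative at
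  the leaves and nonpositive at the root, so it vanishes everywhere.
\end{proof}

\section{Detecting isomorphisms}

Our goal here is to show that, for suitable splittings, an epimorphism
which embeds the vertex groups and preserves $\delta$ is an isomorphism.

\begin{definition}[Block tree]
  Let a finitely generated group $P$ act cocompactly on a tree $T$ with at
  least one edge, preserving a bipartition of the vertices into
  \term{blocks} and \term{joints}. Let $y_1,\dotsc,y_m$ represent the orbits
  of blocks, and suppose that their stabilizers $A_1,\dotsc,A_m$ are
  finitely generated and locally indicable. We call $T$ a \term{block tree}
  in either of two cases.
  \begin{itemize}
  \item[(F)] $T$ is the Bass--Serre tree of $P=A_1*\dotsb*A_m$, regarded as
    a star of groups whose center is a joint with trivial group. Put
    $e(T)=\sum\delta(A_i)$.
  \item[(A)] Joint stabilizers are abelian, and the stabilizers of the edges
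    at $y_i$ are pairwise distinct, nontrivial, maximal abelian subgroups
    of $A_i$. Put $e(T)=1+\sum(\delta(A_i)-1)$.
  \end{itemize}
\end{definition}

No nontrivial element fixes two edges at a block. So if $P$ is torsion free,
the stabilizer of a line is cyclic, and every $\zee^2<P$ fixes a vertex.

\begin{theorem}[Rigidity]
  \label{thr:rigidity}
  Let $T$ be a block tree for $P$ with separated block stabilizers. Let $H$
  be locally indicable, and let $\psi\colon P\onto H$ be injective on block
  stabilizers. Then $\delta(H)\leq e(T)$. If equality holds and $\psi$ is
  also injective on joint stabilizers, then $\psi$ is an isomorphism and $H$
  is separated.
\end{theorem}

\begin{proof}
  Identify $A_i$ with its image in $H$. Let $U_i=V(A_i)$ in case (F) and
  $U_i=U(A_i)$ in case (A), and consider the natural linear map
  \[\pi\colon M=\bigoplus_i\D_H\otimes_{\D_{A_i}}U_i\longrightarrow V(H).\]

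  We assign a point $q(x)\in V(H)$ to each joint $x$, and a point
  $q_i(x)\in V(A_i)$ to each joint adjacent to $y_i$. In case (F), let $x_0$
  be the joint adjacent to all the $y_i$, and put $q(gx_0)=d\psi(g)$ and
  $q_i(ax_0)=da$ for $a\in A_i$. In case (A), let $q(x)$ be the fixed point
  of the image of the stabilizer of $x$, a nontrivial abelian group. Let
  $q_i(x)$ be the fixed point of the stabilizer of the edge $[y_i,x]$. These
  assignments are equivariant for the affine actions, and $q_i(x)$ maps to
  $q(x)$. Differences of values of $q_i$ lie in $U_i$. Each $q_i$ is
  injective; in case (A) this is because $A_i$ is separated.

  For joints $x$ and $x'$ define
  \[
    \kappa(x,x')=\sum_y\psi(g)\otimes
      \bigl(q_i(g^{-1}x_y^+)-q_i(g^{-1}x_y^-)\bigr)\in M.
  \]
  The sum is over the blocks $y=gy_i$ of the segment $[x,x']$, and $x_y^-$
  and $x_y^+$ are the joints before and after $y$. Each term is nonzero and
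  independent of the choice of $g$. The image of the sum telescopes:
  \begin{equation}
    \label{eq:telescope}
    \pi\kappa(x,x')=q(x')-q(x).
  \end{equation}
  Since $q(gx)-q(x)=(\psi(g)-1)q(x)+d\psi(g)$, it follows that
  $V(H)=\pi(M)+\D_Hq(x)$. In case (F) we may take $q(x)=0$. Hence
  $\delta(H)\leq e(T)$.

  From now on assume that equality holds and that $\psi$ embeds the joint
  stabilizers. Then $\pi$ is injective. Its image is $V(H)$ in case (F) and
  $U(H)$ in case (A).

  Choose bases of the $U_i$. By Lemma~\ref{lem:series}, an element
  $\xi\in M$ is then a finite list of series in $\Q((H))$. For a block
  $y=gy_i$, let $\xi_y$ be the restriction to the coset $\psi(g)A_i$ of
  those series which belong to the $i$--th summand. Put $K=\Ker(\psi)$. The
  components $\xi_y$ are indexed by the $K$--orbits of blocks. By
  Lemma~\ref{lem:series}, the term of $\kappa(x,x')$ belonging to $y$ has
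  just one nonzero component, the one at $Ky$.

  The group $K$ acts freely on $T$. If $K\neq1$, then $K\backslash T$
  contains an embedded circle. It lifts to a segment $[x,kx]$, with
  $1\neq k\in K$ and $x$ a joint, whose blocks lie in distinct $K$--orbits.
  Then $\kappa(x,kx)\neq0$, whereas $\pi\kappa(x,kx)=0$ by
  \eqref{eq:telescope}. So $K=1$, and we identify $P$ with $H$.

  Finally, suppose that $S=\group{a,b}$ is nonabelian and that
  $p(a)=p(b)=p$. If $S$ fixes a vertex of $T$, that vertex is a block, and
  after conjugation $S<A_i$. The difference $u\in U_i$ of the fixed points
  of $a$ and $b$ in $V(A_i)$ is nonzero, yet $\pi(1\otimes u)=0$. This is
  impossible.

  So $S$ contains a hyperbolic element $g$. As $S$ is not cyclic, some
  conjugate $f$ of $g$ in $S$ has a different axis. The two axes share no
  ray, since otherwise $[f,g]$ would fix a ray and be trivial. Let $x$ be a
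  joint on the axis of $g$, and write $p-q(x)=\pi\xi$. Both $g$ and $f$ fix
  $p$, so \eqref{eq:telescope} gives
  \[\xi-g\xi=\kappa(x,gx),\qquad\xi-f\xi=\kappa(x,fx).\]
  Let $y$ be a block of $[x,gx]$. By the first equation,
  $\xi_{g^ny}-g\xi_{g^{n-1}y}$ is nonzero exactly when $n=0$. So
  $\xi_{g^ny}\neq0$ either for all $n\geq0$ or for all $n<0$. Choose such a
  block $z=g^ny$ so far from the axis of $f$ that the orbit $\group{f}z$
  misses $[x,fx]$. By the second equation, $\xi_{f^nz}=f^n\xi_z$ for all
  $n\in\zee$. Thus the support of one of the series in $\xi$ contains a set
  $\{f^nh\mid n\in\zee\}$. In a left order the sequence $f^nh$ is strictly
  monotone, so this set has no least element. This contradiction shows that
  $H$ is separated.
\end{proof}

To apply the theorem at a node of a hierarchy, we enlarge the edge group to
full centralizers.

\begin{definition}[Unfolding]
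  \label{def:unfolding}
  Let $N$ be a CSA group, and let $A$ and $B$ be finitely generated locally
  indicable subgroups. In each case below we define an abelian subgroup
  $Z<N$ and a group $P$ with an epimorphism $P\onto N$, the
  \term{unfolding} of $N$.
  \begin{itemize}
  \item[(a)] $N=\group{A,B}$. Put $Z=1$ and $P=A*B$.
  \item[(b)] $N=\group{A,B}$ and $1\neq c\in A\cap B$. Put
    $Z=\group{Z_A(c),Z_B(c)}$ and $P=A*_{Z_A(c)}Z*_{Z_B(c)}B$.
  \item[(c)] $N=\group{A,t}$, $1\neq c\in A$ and $c'=tct^{-1}\in A$. If
    $c'=aca^{-1}$ for some $a\in A$, put $Z=\group{Z_A(c),t^{-1}a}$ and
    $P=A*_{Z_A(c)}Z$. Otherwise put $Z=\group{Z_A(c),t^{-1}Z_A(c')t}$, and
    form $P$ by joining $A$ to $Z$ along two edges with groups $Z_A(c)$ and
    $Z_A(c')$. The stable letter of the second edge maps to $t$.
  \end{itemize}
\end{definition}

In the last situation $Z_A(c)$ and $Z_A(c')$ are not conjugate in $A$, by
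\eqref{eq:csa}. So in every case the Bass--Serre tree $T$ of $P$ is a block
tree with joint group $Z$. The map $P\onto N$ embeds the vertex groups, and
$e(T)$ is given by the formulas of Lemma~\ref{lem:delta}(2).

\begin{corollary}
  \label{cor:separated}
  A CSA group with a hierarchy is separated. It has finitely many abelian
  subgroups such that every $\zee^2$ in it is conjugate into one of them.
\end{corollary}

\begin{proof}
  Both statements are clear for leaves. Suppose they hold for the children
  of a node $N$. By Lemma~\ref{lem:delta} and Theorem~\ref{thr:rigidity},
  the unfolding $P\onto N$ is an isomorphism and $N$ is separated. Each
  $\zee^2<N$ is then conjugate into a child or into $Z$.
\end{proof}

\section{Constructing short hierarchies}

Sela bounds the depth of the analysis lattice of a limit group
quadratically in $\betti$~\cite[Proposition~4.3]{sela}, and Louder bounds it
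linearly in the rank~\cite{louderI}. Rigidity gives a bound on the height
which is linear in $\betti$ and uses no linear representations. As
in~\cite{cg}, the splittings come from extensions of centralizers.

Let $\Gamma$ be a nonabelian torsion free hyperbolic group. Kharlampovich
and Myasnikov prove that every $\Gamma$--limit group embeds in a group
obtained from $\Gamma$ by finitely many extensions of centralizers, and that
such groups are $\Gamma$--limit groups~\cite[Theorems~C--E]{km}. They are
CSA, this being a universal property. We may write the extensions as
\begin{equation}
  \label{eq:tower}
  \Gamma_0=\Gamma,\qquad
  \Gamma_k=\Gamma_{k-1}*_{\group{w_k}}(\group{w_k}\times\zee^{r_k}),
\end{equation}
with $\group{w_k}$ maximal abelian in $\Gamma_{k-1}$. Indeed, a noncyclic
maximal abelian subgroup of such a group is conjugate to some
$\group{w_k}\times\zee^{r_k}$, and extending it only increases $r_k$.

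\begin{theorem}[Heights of limit groups]
  \label{thr:limitheight}
  Let $\Gamma$ be a nonabelian torsion free hyperbolic group of finite
  height. Every $\Gamma$--limit group $L$ is CSA and satisfies
  \[\hgt(L)\leq\hgt(\Gamma)+2\betti(L).\]
\end{theorem}

\begin{proof}
  Embed $L$ in $\Gamma_m$. Let $\rho_k\colon\Gamma_k\to\Gamma_{k-1}$ be the
  retraction killing $\zee^{r_k}$, and put $Q_m=L$ and
  $Q_{k-1}=\rho_k(Q_k)$. The amalgam \eqref{eq:tower} induces a finite graph
  of groups decomposition of $Q_k$, with cyclic edge groups closed under
  taking roots. Call a vertex a block if its group lies in a conjugate of
  $\Gamma_{k-1}$ stabilizing it, and a joint otherwise. Joint groups are
  abelian, and $\rho_k$ embeds the block groups in $Q_{k-1}$. So
  $\hgt(Q_k)\leq\hgt(Q_{k-1})+1$, while $\hgt(Q_0)\leq\hgt(\Gamma)$. In
  particular all finitely generated subgroups of the $Q_k$ are separated.

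  Since $\delta(L)\leq\betti(L)$, it now suffices to show that
  $\delta+\betti$ drops whenever $Q_k\onto Q_{k-1}$ is proper. Deleting the
  edges with trivial group gives $Q_k=P_1*\dotsb*P_n$. Each $P_i$ is
  infinite cyclic, or is a vertex group, or has a block tree $T_i$ of type
  (A). In the last case $e(T_i)=\delta(P_i)$ by Lemma~\ref{lem:delta}(2).
  Hence $\delta(\rho_k(P_i))\leq\delta(P_i)$, by Theorem~\ref{thr:rigidity}
  in the last case and trivially in the others. Therefore
  \[
    \delta(Q_{k-1})\leq\sum\delta(\rho_k(P_i))\leq\sum\delta(P_i)
    =\delta(Q_k).
  \]
  Suppose that equality holds throughout and that
  $\betti(Q_{k-1})=\betti(Q_k)$. A nontrivial element of a joint group
  killed by $\rho_k$ would have nonzero image under the projection
  $\Gamma_k\to\zee^{r_k}$, and killing it would lower $\betti$. So $\rho_k$
  embeds the joint groups. It then embeds each $P_i$, using
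  Theorem~\ref{thr:rigidity} for those with a block tree. By case (F) of the
  same theorem it embeds $Q_k$.
\end{proof}

The \term{size} of a hierarchy is the sum of the ranks of its leaves, plus
the number of nodes of type (b), plus twice the number of nodes of type (c).
For a child $A$ of a $\zee$--node, let $A^\circ$ be the quotient of $A$ by
the normal closure of the edge elements of that node.

\begin{lemma}[Short hierarchies]
  \label{lem:short}
  Let $L$ be CSA of height at most $h$, and let $b=\betti(L)$. Then $L$ has
  a hierarchy of size at most $4b(h+1)$ in which $\betti(A^\circ)<b$ for
  every child $A$ of a $\zee$--node. If $b\leq1$ there are no $\zee$--nodes.
\end{lemma}

\begin{proof}
  Declare a node to be a leaf as soon as it is abelian. If $L$ is
  nonabelian, take a graph of groups realizing its height. Collapse edges
  until no edge, other than a loop, carries a whole adjacent vertex group.
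  Remove the edges outside a maximal tree one at a time, and then those of
  the tree. This is one round. Repeat with the nonabelian vertex groups;
  there are at most $h$ rounds.

  No child is trivial. The children of a node of type (b) are noncyclic,
  because they properly contain a nontrivial subgroup which is closed under
  taking roots. The child of a node of type (c) is noncyclic, because
  otherwise \eqref{eq:csa} would make the node abelian. Put
  $\beta=\betti-1$. Then $\beta(N)$ is at least the sum of the values of
  $\beta$ on the children of $N$, and exceeds that sum by one in type (a).
  Induction from the leaves shows that each noncyclic node has
  $\beta(N)\geq1$, and that the ranks of the leaves below it sum to at most
  $2\beta(N)$. This gives the last statement. It also shows that the leaves
  and the nodes of type (b) each contribute at most $2b$ to the size.

  None of the groups decomposed in a given round lies below another, so
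  their values of $\beta$ sum to at most $b$. Such a group $N$ gives at most
  $\betti(N)\leq2\beta(N)$ nodes of type (c) in that round. The size is thus
  at most $2b+2b+4bh$.

  In type (b) we have $\betti(A)\leq\betti(N)-\beta(B)<b$. In type (c) the
  node $N$ maps onto $A^\circ*\zee$, so $\betti(A^\circ)<b$.
\end{proof}

\section{Constructing long chains}

In this section we prove the two lower bounds. Both rest on the observation
that a relation $[t,w]=1$ stops constraining $t$ once $w$ dies. The same
generator can then be constrained again.

\subsection{Limit groups}

\begin{lemma}[Doubling]
  \label{lem:doubling}
  Let $L\onto L'$ be a proper epimorphism of limit groups, with $L$
  nonabelian. Then there is a chain of limit groups
  $L*\zee\onto M\onto L'*\zee$.
\end{lemma}

\begin{proof}
  We first find a nontrivial element of the kernel with cyclic centralizer
  in $L$. Embed $L$ in a group $\Gamma_k$ as in \eqref{eq:tower}, with
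  $\Gamma=\free$ and $k$ minimal. If $k=0$ any nontrivial element of the
  kernel will do. Otherwise $L$ fixes no vertex of the Bass--Serre tree of
  $\Gamma_k$, which is a block tree, so $L$ has a hyperbolic element $f$.
  Let $g\neq1$ lie in the kernel. If $g$ is elliptic, its fixed set is
  bounded, so $gf^ngf^{-n}$ is hyperbolic for large $n$. Thus the kernel
  contains a hyperbolic element, whose centralizer in $L$ is a cyclic group
  $\group{w}$.

  As $L'$ is torsion free, $w$ dies in $L'$. The extension of centralizer
  $M=\group{L,t\mid[t,w]=1}$ is a limit group, as are free products of
  limit groups~\cite{cg}. The map $L*\group{t}\onto M$ kills $[t,w]\neq1$,
  and the map $M\onto L'*\group{t}$ kills $w\neq1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thr:main}]
  We build a chain of length $k=3\cdot2^{N-2}$ which starts at $\free_N$,
  ends with $\zee^2\onto\zee\onto1$, and has no other abelian terms. For
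  $N=2$ take $\free_2\onto\zee^2\onto\zee\onto1$. Given the chain for $N$,
  take the free product of each term with $\zee$, and apply
  Lemma~\ref{lem:doubling} to the first $k-2$ maps. The result has length
  $2k-2$ and ends with $\free_2\onto\zee$. Factor this last map through
  $\zee^2$ and append the trivial group. The length is now $2k$.
\end{proof}

\subsection{Groups of bounded height}

Outside the class of limit groups, the step which imposes $[t,w]=1$ can
itself be replaced by a long chain, at the cost of one unit of height.

\begin{lemma}
  \label{lem:hnn}
  Let $H$ be CSA of height at most $h$. Suppose that $u,v\neq1$ generate
  maximal abelian subgroups of $H$, and that $u$ is not conjugate to
  $v^{-1}$. Then $\group{H,t\mid tut^{-1}=v}$ is CSA of height at most
  $h+1$.
\end{lemma}

\begin{proof}
  The group is torsion free and has a block tree of type (A) with block
  group $H$. If $u$ and $v$ are not conjugate, subdivide the edge. If they
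  are, the group is $H*_{\group{u}}(\group{u}\times\zee)$. A nontrivial
  element $c$ has an axis, or fixes exactly one joint, or fixes one block
  and nothing else. If $gcg^{-1}$ commutes with $c$, then $g$ preserves this
  axis, joint or block. Its stabilizer is CSA, so $Z(c)$ is abelian and
  \eqref{eq:csa} holds. The centralizer of $u$ is $\group{u}$ or
  $\group{u}\times\zee$, so $\group{u}$ is closed under taking roots.
\end{proof}

Let $X$ be a finite set, $x\in X$ and $Y=X\setminus\{x\}$. A \term{killing
chain} on $X$ is a chain of CSA groups of finite height
\[\C\colon\ \free(X)=C_0\onto C_1\onto\dotsb\onto C_l=\free(Y)\]
whose composition kills $x$ and fixes $Y$. Write $\len{\C}=l$ and
$\hgt(\C)=\max\hgt(C_i)$. If $x\in S\subset X$, we say that $\C$ is
\term{supported} on $S$ if some nontrivial element of $\free(S)$ dies in
$C_1$. The killing chain of length one is supported on every such $S$.

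Call $w\in\free(Y)$ \term{generic} for $\C$ if it is nontrivial, is not a
proper power, and lies in the image of no $\zee^2<C_i$. By
Corollary~\ref{cor:separated}, the last condition excludes only finitely
many conjugacy classes of nonpowers. If $w$ is generic, the centralizer in
$C_i$ of any preimage of $w$ has rank one, so it embeds in $\group{w}$ and is
generated by that preimage. Thus Lemma~\ref{lem:hnn} applies to
\[C_i^w=\group{C_i,t\mid twt^{-1}=xw}.\]
Since $C_i<C_i^w$, these groups form a chain $\C^w$ of CSA groups, of length
$\len{\C}$ and height at most $\hgt(\C)+1$. Eliminating $x=[t,w]$, we see
that $\C^w$ runs from $\free(Y\cup\{t\})$ to $\group{Y,t\mid[t,w]=1}$.

\begin{lemma}[Splicing]
  \label{lem:splice}
  Let $2\leq m\leq n-2$. Let $\C$ and $\E$ be killing chains on $n$ letters,
  supported on $m$ and $m+2$ letters respectively, and let $\I$ be a killing
  chain on $n-1$ letters. Then there is a killing chain on $n$ letters,
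  supported on $m+2$ letters, of length $\len{\C}+\len{\E}+\len{\I}-1$ and
  of height at most
  \[\max\{\hgt(\C),\ \hgt(\E)+1,\ \hgt(\I)+2\}.\]
\end{lemma}

\begin{proof}
  Let $\C$ have letters $X$ and support $S$, and choose distinct
  $s,t\in X\setminus S$. Name the letters of $\I$ so that it kills a new
  letter $z$ and retains $X\setminus\{s,t\}$. Name those of $\E$ so that it
  kills a new letter $z'$, retains $X\setminus\{t\}$, and is supported on
  $S\cup\{s,z'\}$.

  The kernel of $\free(S)\to C_1$ is nontrivial, normal and closed under
  taking roots, so it contains infinitely many conjugacy classes of
  nonpowers. Choose $u$ in it which is generic for $\I$. Let
  $J_0\onto\dotsb\onto J_l$ be the chain $\I^u$, with stable letter $s$.
  Then $J_0=\free(X\setminus\{t\})$, and $J_l$ is obtained from $J_0$ by
  killing $z=[s,u]$.

  We claim that $w_k=[z^k,s]$ generates a maximal abelian subgroup of $J_i$
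  for all $k\geq1$ and $i<l$. Consider the Bass--Serre tree of the HNN
  extension $J_i$ of $I_i$. The element $z^k$ is nontrivial in $I_i$ and
  dies in $I_l$, while the edge groups embed in $I_l$. So $z^k$ fixes only
  one vertex, and $sz^{-k}s^{-1}$ fixes only an adjacent one. Let
  $\varepsilon$ be the edge between them. Then $w_k$ has translation length
  two, and its axis contains $\varepsilon$ and $z^k\varepsilon$. By
  malnormality no nontrivial element fixes both edges, so the centralizer of
  $w_k$ acts faithfully on the axis by translations. A proper root of $w_k$
  would have translation length one, hence exponent sum $\pm1$ in $s$. But
  $w_k$ has exponent sum zero. This proves the claim.

  In the free group $J_0$ the $w_k$ are nonpowers of unbounded cyclic
  length, so some $w=w_k$ is generic for $\E$. Follow $\E^w$ from $\free(X)$
  to $\group{J_0,t\mid[t,w]=1}$. Continue through the groups
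  $\group{J_i,t\mid[t,w]=1}$ for $0<i<l$, to which Lemma~\ref{lem:hnn}
  applies. The last group reached maps properly onto $J_l*\group{t}$. This
  in turn maps onto $C_1$, because $u$ dies in $C_1$. Compose these two maps
  and finish along $\C$.

  The result is a killing chain of the stated length and height. Its first
  map kills a nontrivial element of $\group{S,s,z'}$. As $z'=[t,w]$, this
  subgroup lies in $\free(S\cup\{s,t\})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:height}(2)]
  Let $n\geq4$, and suppose that some killing chain on $n-1$ letters has
  length $l$ and height at most $\eta$. Let $2p+2\leq n$ and $q\geq0$. We
  claim that there is a killing chain on $n$ letters, supported on $2p+2$
  letters, of height at most $\eta+q+1$ and of length
  \[l\binom{p+q}{p}-l+1.\]
  If $p=0$ or $q=0$, take the chain of length one. Otherwise splice the
  chains for $(p-1,q)$ and $(p,q-1)$ with the given chain.

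  Take $p=\lfloor n/2\rfloor-1$ and $q=\lfloor h/b\rfloor-1\geq h/(2b)$.
  Since $\binom{p+q}{p}\geq1+(q/p)^p$, for $n\leq b$ the length has been
  multiplied by at least $(h/b^2)^p$, and the bound on the height has grown
  by $q+1$. Start with the chain of length one on three letters and do this
  for $n=4,\dotsc,b$. The final height is at most $b(q+1)\leq h$, and the
  exponents $p$ sum to $\lfloor(b-2)^2/4\rfloor$.
\end{proof}

\section{Following a hierarchy along a chain}

Theorem~\ref{thr:rigidity} asks that joint groups embed, so we must keep
track of abelian subgroups as well as edge elements. For a group $L$, let
$\A(L)$ be the rational vector space generated by symbols $\hat g$, for
$g\in L$, with the relations
\[
  \widehat{fgf^{-1}}=\hat g,\qquad\qquad
  \widehat{fg}=\hat f+\hat g\quad\text{if }[f,g]=1.
\]
We call $\hat g$ the \term{class} of $g$. The space $\A(L)$ is functorial in
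$L$. If $L$ is CSA then $\A(L)=\bigoplus Z\otimes\Q$, where $Z$ runs over
representatives of the conjugacy classes of maximal abelian subgroups. In
that case every nontrivial element has nonzero class.

\begin{definition}[Model]
  Let $L$ be CSA of finite height. A \term{model} $(G,\varphi,W)$ for $L$
  consists of a group $G$ with a hierarchy, an epimorphism
  $\varphi\colon G\onto L$ which kills no edge element, and a subspace
  $W\subset\A(L)$ which contains the classes of the images of the following:
  \begin{itemize}
  \item all elements of leaves, and all edge elements;
  \item for each node of type (c) such that $\varphi(c)$ and $\varphi(c')$
    are conjugate in $\varphi(A)$, some element $t^{-1}a$ with $a\in A$ and
    $\varphi(aca^{-1})=\varphi(c')$.
  \end{itemize}
  The \term{complexity} of the model is $\delta(G)$. The model
  \term{survives} a homomorphism $L\to H$ if the induced map $W\to\A(H)$ is
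  injective.
\end{definition}

The group $G$ need not be CSA. This freedom is what makes models easy to
repair.

\begin{lemma}[Few models suffice]
  \label{lem:tracking}
  Let $L_0\onto\dotsb\onto L_k$ be a chain of CSA groups of height at most
  $h$, with $\betti(L_0)\leq b$ and $b\geq2$. Put
  \[\sigma=4b(h+1),\qquad K=1+\sigma+\dotsb+\sigma^b.\]
  The set of indices can be divided into at most $K$ intervals with the
  following property. For each interval $[i,j]$, the group $L_i$ has a model
  $(G,\varphi,W)$ which survives $L_i\to L_j$, and $L_0\to L_i$ is an
  epimorphism $L_0\onto G$ followed by $\varphi$.
\end{lemma}

\begin{proof}
  We construct groups with hierarchies $L_0=G_0\onto G_1\onto\dotsb$ and
  compatible epimorphisms $\varphi_j\colon G_j\onto L_j$ which kill no edge
  element. Each $\zee$--node will carry a \term{label} $\ell$ such that
  $\betti(A^\circ)<\ell$ for each of its children $A$. Give $G_0$ the
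  hierarchy of Lemma~\ref{lem:short}, with all labels equal to $b$.

  Suppose that $G_j$ has been built. Call a $\zee$--node \term{dead} if its
  edge elements die in $L_{j+1}$. If there is a dead node, choose one, $N$,
  with no dead ancestor, and let $\ell$ be its label. Write $\overline{A}$
  and $\overline{B}$ for the images of its children in $L_{j+1}$. The map
  $N\to L_{j+1}$ factors through the quotient
  \[
    N'=\overline{A}*\overline{B}\ \text{ in type (b)},\qquad
    N'=\overline{A}*\group{t}\ \text{ in type (c)},
  \]
  where $\group{t}$ is infinite cyclic. Discard $N$ and its descendants, and
  put $N'$ in its place as a node of type (a). Give the two factors the
  hierarchies of Lemma~\ref{lem:short}, with all labels equal to $\ell-1$.
  This is allowed, since $\overline{A}$ is a quotient of $A^\circ$ and so
  $\betti(\overline{A})\leq\ell-1$, and likewise for $\overline{B}$.

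  Now rebuild each ancestor of $N$ by the same kind of splitting as before,
  using the images of its edge elements. These have infinite order, since
  they survive in $L_{j+1}$. Each ancestor is thereby replaced by a quotient
  through which its map to $L_{j+1}$ factors. We regard it as the same node,
  and it keeps its label. None of the new nodes is dead, so after finitely
  many such \term{repairs} no dead node remains. The result is $G_{j+1}$.

  Call the initial hierarchy, or the set of nodes created by one repair, a
  \term{batch}. Since $\betti(N')\leq\betti(N)\leq b$, every batch has size
  at most $\sigma$. Each $\zee$--node is repaired at most once, so a batch
  gives rise to at most $\sigma$ batches of the next generation. The labels
  in generation $m$ are $b-m$, so by Lemma~\ref{lem:short} generation $b-1$
  has no $\zee$--nodes. The sizes of all batches therefore sum to at most
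  $\sigma+\dotsb+\sigma^b=K-1$.

  When a batch is created during the construction of $G_j$, \term{mark} the
  images in $L_j$ of a basis of each of its leaves and of one edge element
  of each of its $\zee$--nodes. For a node of type (c), consider the first
  $j$, if any, such that the node is present in $G_j$ and $\varphi_j(c)$ and
  $\varphi_j(c')$ are conjugate in $\varphi_j(A)$. Mark one corresponding
  element $\varphi_j(t^{-1}a)$. Its images serve at all later times, because
  repairs do not change the image of a node which is retained. In all, at
  most $K-1$ elements are marked.

  Let $W_j\subset\A(L_j)$ be spanned by the classes of the images of all
  elements marked up to time $j$. Then $(G_j,\varphi_j,W_j)$ is a model for
  $L_j$. The space $W_{j+1}$ is spanned by the image of $W_j$ and the newly
  marked elements. So the dimensions of the kernels of the maps
  $W_j\to W_{j+1}$ sum to at most $K-1$. Cut the set of indices wherever
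  this kernel is nonzero.
\end{proof}

\section{Lowering the complexity}

It remains to bound the length of an interval along which one model
survives. The induction is driven by the following theorem.

\begin{theorem}[The complexity drops]
  \label{thr:drop}
  Let $(G,\varphi,W)$ be a model for $L$, and let $\psi\colon L\onto H$ be a
  proper epimorphism onto a locally indicable group. If the model survives
  $\psi$, then $\delta(H)<\delta(G)$.
\end{theorem}

\begin{proof}
  Suppose that $\delta(H)\geq\delta(G)$. The map $\psi$ kills no nontrivial
  element whose class lies in $W$. In particular $\psi\varphi$ kills no edge
  element, so $\delta(\psi\varphi(N))=\delta(N)$ for all nodes $N$, by
  Lemma~\ref{lem:delta}(4). We prove the following by induction from the
  leaves.
  \begin{enumerate}
  \item $\psi$ is injective on $\varphi(N)$.
  \item The elements of every $\zee^2<\varphi(N)$ have their classes in $W$.
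  \end{enumerate}
  At the root, (1) contradicts properness of $\psi$.

  For a leaf, every element of $\varphi(N)$ has its class in $W$, and both
  statements follow. Let $N$ be a node whose children satisfy them. Form the
  unfolding $P\onto\varphi(N)$ from the images of the children, edge
  elements and stable letter of $N$. Where an element $a$ is needed, use the
  one provided by the model. Let $T$ be the block tree and $Z$ the joint
  group. The block groups are finitely generated subgroups of $L$, so they
  are separated by Corollary~\ref{cor:separated}. By (1), each child
  satisfies $\delta(\varphi(A))=\delta(\psi\varphi(A))=\delta(A)$. Hence
  \[e(T)=\delta(N)=\delta(\psi\varphi(N)).\]

  Suppose that an element $g$ of the image of a child commutes with the
  image $\overline{c}$ of an edge element of $N$. If
  $\group{g,\overline{c}}$ is cyclic, the class of $g$ is a rational
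  multiple of that of $\overline{c}$. Otherwise
  $\group{g,\overline{c}}\cong\zee^2$ and (2) applies. In both cases
  $\hat g\in W$. So the abelian group $Z$ is generated by elements with
  classes in $W$. All its elements then have classes in $W$, and $\psi$
  embeds $Z$.

  By Theorem~\ref{thr:rigidity}, the composition
  $P\onto\varphi(N)\onto\psi\varphi(N)$ is an isomorphism. This proves (1).
  It also shows that $\varphi(N)\cong P$, so each $\zee^2<\varphi(N)$ is
  conjugate into a block group or into $Z$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:height}(1)]
  Fix a chain $L_0\onto\dotsb\onto L_k$ as in the statement, and let $\sigma$
  and $K$ be as in Lemma~\ref{lem:tracking}. Say that an interval $[i,j]$
  has \term{complexity at most $d$} if $L_i$ has a model $(G,\varphi,W)$ of
  complexity at most $d$ which survives $L_i\to L_j$. We claim that for
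  $d\geq1$ such an interval has at most $(K+1)^{d-1}$ elements.

  Suppose that $j>i$, and apply Lemma~\ref{lem:tracking} to
  $L_{i+1}\onto\dotsb\onto L_j$. For each of the resulting intervals
  $[i',j']$, the group $G'$ of its model fits into a factorization
  \[L_i\onto L_{i+1}\onto G'\onto L_{i'}\onto L_j.\]
  The map $L_i\onto G'$ is proper, $G'$ is locally indicable, and
  $(G,\varphi,W)$ survives this map. By Theorem~\ref{thr:drop},
  $\delta(G')\leq d-1$.

  If $d=1$, then $G'$ is trivial and $W=0$. The hierarchy of $G$ then has no
  $\zee$--nodes and its leaves die in $L_i$. So $L_i$ is trivial, which is
  impossible when $j>i$. If $d\geq2$, induction shows that $[i,j]$ has at
  most $1+K(K+1)^{d-2}\leq(K+1)^{d-1}$ elements. The claim follows.

  Now apply Lemma~\ref{lem:tracking} to the whole chain. Each of its models
  has $\delta(G)\leq\betti(G)\leq b$. Since $b\geq2$, we have
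  $K+1\leq(\sigma+1)^b$, and therefore
  \[k+1\leq K(K+1)^{b-1}\leq(\sigma+1)^{b^2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thr:main}]
  We have $\hgt(\free)=1$. By Theorem~\ref{thr:limitheight}, all terms of
  the chain are CSA of height at most $2N+1$. By
  Theorem~\ref{thr:height}(1), the length is less than
  $(8N^2+8N+1)^{N^2}\leq(4N)^{2N^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:hyperbolic}]
  Virtually cyclic subgroups are quasiconvex, so $\Gamma$ has a quasiconvex
  hierarchy ending in finite groups. A hyperbolic group with such a
  hierarchy is virtually compact special~\cite[Theorem~13.3]{wise}. Hence
  $\Gamma$ is virtually torsion free and its quasiconvex subgroups are
  separable~\cite{hw}.

  Each of the finitely many infinite edge groups $C$ has finite index in a
  maximal virtually cyclic subgroup $E(C)$ of $\Gamma$. By separability
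  there is a torsion free normal subgroup $\Gamma'$ of finite index with
  $\Gamma'\cap E(C)<C$ for all of them. Then $\Gamma'\cap C$ is cyclic and
  closed under taking roots in $\Gamma'$. Intersecting the successive
  splittings with $\Gamma'$ shows that $\Gamma'$ has finite height. By
  Theorems~\ref{thr:limitheight} and~\ref{thr:height}, the length of a chain
  of $\Gamma'$--limit groups is bounded in terms of $\Gamma'$ and the rank.
  If $\Gamma'$ is abelian, use Theorem~\ref{thr:main} instead.

  Let $F'$ be the intersection of the kernels of all homomorphisms
  $\free_N\to\Gamma/\Gamma'$. It has finite index in $\free_N$. Given a
  chain of $\Gamma$--limit groups and an epimorphism $\free_N\onto L_0$, let
  $L_i'$ be the image of $F'$ in $L_i$. Every homomorphism $L_i\to\Gamma$
  carries $L_i'$ into $\Gamma'$. So the $L_i'$ are $\Gamma'$--limit groups,
  of rank at most that of $F'$. At each step, either
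  $L_i'\onto L_{i+1}'$ is proper or the index $[L_i:L_i']$ decreases. Each
  alternative occurs a number of times bounded in terms of $\Gamma$ and $N$.
\end{proof}

\end{document}
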